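\documentclass{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\mA}{\mathcal A}
\newcommand{\mN}{\mathcal N}
\newcommand{\mP}{\mathcal P}
\newcommand{\fM}{\mathfrak M}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CP}{\mathbb CP}
\newcommand{\w}{\omega}
\newcommand{\G}{\Gamma}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\Dh}{\mathrm{Diff}_h}
\newcommand{\hq}{/\!\!/}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title[Symplectomorphism groups of positive rational surfaces]{The symplectomorphism group of a positive rational surface and the moduli of complex structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

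\begin{abstract}
Let $(X,\w)$ be a symplectic rational surface with $c_1\cdot[\w]>0$ and any number of blow-ups. We prove that the monodromy map, from the moduli stack of marked complex surfaces polarized by $[\w]$ to $BSymp_h(X,\w)$, is an isomorphism on integral homology. When $\w$ is of type $\mathbb A$, an open and dense condition, it is a weak homotopy equivalence. This determines the homotopy type of $Symp_h(X,\w)$ and shows that the space of compatible integrable complex structures is weakly contractible. The homological comparison holds more generally for resolutions of singular rational surfaces with $c_1\cdot[\w]>0$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(X,\w)$ be a symplectic rational surface, and let $Symp_h(X,\w)$ be the group of symplectomorphisms acting trivially on homology. By Moser's argument, a family of K\"ahler surfaces with constant K\"ahler class is a symplectic fiber bundle. So there is a \textbf{monodromy map}
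\[
\mu:\fM_\w\longrightarrow BSymp_h(X,\w),
\]
where $\fM_\w$ is the homotopy type of the moduli stack of marked complex surfaces on which $[\w]$ is K\"ahler. Its homotopy fiber is the space $\mathcal J^{int}_\w$ of $\w$-compatible integrable complex structures. To ask whether $\mu$ is an equivalence is to ask whether algebraic geometry accounts for all the topology of the symplectomorphism group.

The known answers were found mostly one manifold at a time. Gromov \cite{Gro85} treated $\CP^2$ and the monotone quadric. Building on \cite{AM00}, Abreu, Granja and Kitchloo \cite{AGK09} proved that $\mu$ is an equivalence for minimal rational ruled surfaces. Small blow-ups were studied in \cite{LP04,AP13,AKP23}, and monotone surfaces with up to five blow-ups in \cite{Sei08,Eva11}. For an arbitrary form on $\CP^2\#5\ov{\CP^2}$, Li, Li and Wu \cite{LLW19} computed $\pi_0$ and the rank of $\pi_1$.

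Less is known for many blow-ups. Li, Li and Wu \cite{LLW22} singled out the following class and computed $\pi_0$ for most of it.

\begin{dfn}
The form $\w$ is \textbf{positive} if $c_1\cdot[\w]>0$. It is of \textbf{type $\mathbb A$} if the root system formed by the classes of Lagrangian spheres is a product, possibly empty, of systems of type $A$.
\end{dfn}

Every form on a surface with at most nine blow-ups is positive, as is every log Calabi--Yau surface. A blow-up of $\CP^2$, with lines of area $1$, is positive exactly when the balls have total capacity less than $3$. Type $\mathbb A$ is an open and dense condition among positive classes. For many blow-ups, the closest earlier result on all homotopy groups is due to Anjos, K\k{e}dra and Pinsonnault \cite{AKP26}, who treat balls of total capacity less than $1$. Our first theorem covers the whole positive cone.

\begin{thm}[Main Theorem 1]\label{t:main}
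Let $(X,\w)$ be a positive symplectic rational surface.
\begin{itemize}
\item The map $\mu$ induces an isomorphism $H_*(\fM_\w;\ZZ)\cong H_*(BSymp_h(X,\w);\ZZ)$.
\item If $\w$ is of type $\mathbb A$, then $\mu$ is a weak homotopy equivalence. Thus $Symp_h(X,\w)\simeq\Omega\fM_\w$, and $\mathcal J^{int}_\w$ is weakly contractible.
\end{itemize}
\end{thm}

\begin{cor}\label{c:main}
For positive $\w$, every $H_i(BSymp_h(X,\w);\ZZ)$ is finitely generated. In type $\mathbb A$, so is every $\pi_i(Symp_h(X,\w))$.

If $X$ is the blow-up of $\CP^2$ at $n\ge2$ balls of equal capacity $c<\min(\frac13,\frac3n)$, then $BSymp_h(X,\w)$ is the homotopy quotient by $PGL_3(\mathbb C)$ of the space of configurations $(x_1,\dots,x_n)$ in $\CP^2$ such that $c\sum_i\mathrm{mult}_{x_i}C<\deg C$ for every plane curve $C$.
\end{cor}

The proof requires a version for singular surfaces. Let $K$ be the canonical class, and $\mP$ the forward cone of classes of positive square.

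\begin{dfn}\label{d:triple}
A \textbf{positive triple} $(X,\G,P)$ consists of a rational surface $X$, a finite set $\G\subset H_2(X;\ZZ)$ with negative definite intersection matrix, and a class $P\in\mP\cap\G^\perp$ with $K\cdot P<0$. Let $\mA(X,\G,P)$ be the space of tamed almost complex structures $J$ such that each class of $\G$ is represented by an irreducible $J$-curve, and $P$ is positive on every other irreducible $J$-curve.
\end{dfn}

One should think of $P$ as a polarization of the surface obtained by contracting $\G$. Write $\Dh$ for the group of homologically trivial diffeomorphisms, $V\hq\Dh$ for a homotopy quotient, and $V^{int}$ for the integrable part of $V$.

\begin{thm}[Main Theorem 2]\label{t:main2}
For every positive triple, the map
\[
\mA(X,\G,P)^{int}\hq\Dh\longrightarrow\mA(X,\G,P)\hq\Dh
\]
is an isomorphism on integral homology.
\end{thm}

For positive forms not of type $\mathbb A$ we obtain only the homological statement, and we make no claim when $c_1\cdot[\w]\le0$.

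\subsection*{The strategy}
Following McDuff \cite{McD01}, we let the class $P$ move. At a wall, the space $\mA(X,\G,P)$ changes by strata which are again of the form $\mA(X,\G',P')$. The integrable locus is transverse to all these strata, by an argument with foliations that uses positivity. So, as in \cite{AGK09}, the comparison can be made stratum by stratum.

Moving $P$ in the direction of $K$ reduces the problem to triples with $\dim\G^\perp=1$. These include the almost complex analogues of log del Pezzo surfaces of rank one. We cannot quote the algebraic classification for them, and Section \ref{s:rank1} proves a substitute with three outcomes. In the first there is a $(-1)$-curve whose blow-down preserves normal crossings, and induction applies. In the second the triple comes from a nodal anticanonical curve on one of four surfaces, which we treat directly in Section \ref{s:nodal}. The third is ruled out by passing to a cover, which is algebraic by induction and violates the orbifold Bogomolov--Miyaoka inequality.

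\begin{rmk}
The use of a curve of minimal anticanonical degree, and of the adjoint classes in Lemma \ref{l:adjoint}, is due to Miyanishi, Tsunoda and D.-Q. Zhang; see \cite{Zh88}. The role of nodal anticanonical curves is known in the algebraic setting from \cite{KM99,PP24}. Symplectic analogues of rank one surfaces are studied in \cite{LN26} for weighted projective planes, and in \cite{JP26} for rational double points.
\end{rmk}

\section{Curves, positive triples, and the monodromy map}

\subsection{Basic facts}
We identify $H_2$ with $H^2$, write $AB$ for the intersection product, and put $\rho=b_2(X)$. All almost complex structures have canonical class $K$ and are tamed by a form with class in $\mP$. A \textbf{curve} is an irreducible reduced $J$-holomorphic subvariety, and a $(-n)$\textbf{-curve} is an embedded sphere of square $-n$. A class is \textbf{effective} if it is a sum, possibly empty, of curves. It is \textbf{nef} if it is non-negative on all curves. \textbf{Exceptional classes} and \textbf{fiber classes} are classes of smooth spheres with $e^2=Ke=-1$, and with $F^2=0$, $KF=-2$, respectively.

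We use the following facts, valid for every tamed $J$.
\begin{enumerate}
\item[(F1)] Distinct curves pair non-negatively, and so do distinct exceptional classes. A curve has $C^2+KC\ge-2$, with equality only for embedded spheres. So a curve with $C^2<0$ and $KC<0$ is a $(-1)$-curve.
\item[(F2)] If $A(A-K)\ge0$, then $A$ or $K-A$ is effective \cite{Tau96,LL95}. In particular, exceptional classes are effective, and every rational class in $\mP$ has an effective multiple. If $D\ne0$ is effective and $D(D+K)\ge0$, then $K+D$ is effective.
\item[(F3)] The symplectic classes are the classes in $\mP$ that are positive on all exceptional classes \cite{LL01}. If $\rho\ge3$, a symplectic class $a$ with $Ka<0$ is a positive combination of exceptional classes \cite[Theorem 2.1]{LLW22}.
\item[(F4)] If $\rho\ge3$, an exceptional class of minimal area is a $(-1)$-curve \cite{Pin08}.
\item[(F5)] If a fiber class $F$ is nef, its representatives are the fibers of a continuous map $X\to S^2$. Reducible fibers are trees of embedded spheres, with the combinatorics of a blown-up fiber. The components of fibers span $F^\perp$ \cite{LZ15,Zh21}. In particular a $(-1)$-curve in a fiber meets at most two other components, and only one if its multiplicity is one.
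\item[(F6)] $\Dh$ acts transitively on the symplectic forms in a given class \cite{McD98,LL01,KK17}.
\end{enumerate}

A \textbf{cycle} is a connected sum $D=D_1+\dots+D_l$ of $l\geq2$ distinct embedded spheres with $D_i(D-D_i)=2$ for all $i$. A \textbf{tripod} is a divisor $D=2E+D_0+D_1+D_2$, where $E$ is a $(-1)$-curve meeting three disjoint embedded spheres $D_j$ once each. In both cases $K+D$ is orthogonal to every component of $D$, and it is effective by (F2).

\begin{lma}\label{l:irr}
Suppose every curve of negative square outside a set $\G$ of curves is a $(-1)$-curve. Then an exceptional class which is non-negative on $\G$ is a $(-1)$-curve.
\end{lma}
\begin{proof}
The class is effective, so it is negative on some curve of negative square. That curve is a $(-1)$-curve, and by (F1) it represents the class.
\end{proof}

\begin{lma}\label{l:walls}
Let $a\in\mP$, and consider the integral classes $C$ with $C^2+KC\ge-2$. Finitely many of them are orthogonal to $a$. All the others have constant sign on a fixed neighborhood of $a$.
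\end{lma}
\begin{proof}
If $bC=0$ with $b\in\mP$, the inequality $-C^2\le KC+2$ bounds the norm of $C$ in the negative definite space $b^\perp$. The bound is uniform for $b$ in a compact set.
\end{proof}

The next statement is proved in Appendix \ref{s:NM}. For $\rho\le10$ see W. Zhang \cite{Zh17}.

\begin{prp}\label{p:NM}
If $a\in\mP$ is positive on every $J$-curve, then $a$ contains a form taming $J$.
\end{prp}

\subsection{Positive triples}
For a set $\G$ of sphere classes of negative square, let $\mA_\G$ be the space of $J$ for which every class in $\G$ is a curve. We write $A\G=\sum_{C\in\G}AC$. We call $\G$ a \textbf{forest} if it consists of embedded spheres that meet pairwise at most once, and its dual graph has no loop. The \textbf{rank} of a triple is $\dim\G^\perp$, and we put
\[
\nu(P)=(KP)^2/P^2.
\]

\begin{lma}\label{l:forest}
If $\mA(X,\G,P)\ne\emptyset$, then $\G$ is a forest, and a $(-1)$-curve in $\G$ meets at most two other members. Moreover $\mA(X,\G,P)$ is $C^0$-open in $\mA_\G$.
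\end{lma}
\begin{proof}
If $D\ne0$ is supported on $\G$, then $P(K+D)<0$, so $K+D$ is not effective. By (F2) this excludes curves of positive arithmetic genus, loops and tripods.

Choose an effective $Z$ supported on $\G$ and negative on each member of $\G$. For $J\in\mA(X,\G,P)$ and small $\epsilon$, the class $P-\epsilon Z$ tames $J$, by Lemma \ref{l:walls} and Proposition \ref{p:NM}. Conversely, if it tames $J'\in\mA_\G$, then $PC>\epsilon ZC\ge0$ for every $J'$-curve $C\notin\G$.
\end{proof}

\begin{dfn}
The \textbf{defect} of a $\Dh$-space $V$ of almost complex structures is $H_*(V\hq\Dh,V^{int}\hq\Dh)$. We call $V$ \textbf{good} if its defect vanishes, and \textbf{strongly good} if $V^{int}\to V$ is a weak equivalence. We apply the same words to triples. Empty spaces are good.
\end{dfn}

By Proposition \ref{p:NM}, $\mA(X,\emptyset,[\w])$ is the space of all $J$ tamed by a form in the class $[\w]$. It is equivariantly equivalent to the space of such forms \cite{McD01}. So by (F6) its homotopy quotient is $BSymp_h(X,\w)$. Its integrable part consists of the complex structures for which $[\w]$ is K\"ahler, and has homotopy quotient $\fM_\w$. Hence the case $\G=\emptyset$ of Theorem \ref{t:main2} is the first part of Theorem \ref{t:main}.

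The induction starts from the following known fact.
\begin{enumerate}
\item[(F7)] Positive triples with $\rho\le2$ are strongly good.
\end{enumerate}
For $\CP^2$ this is \cite{Gro85}. For $\rho=2$ and $\G=\emptyset$ it is \cite[Theorem 1.1]{AGK09}. If $\G$ is a negative section, the tamed, compatible and integrable strata are all equivalent to one orbit of the symplectomorphism group \cite[\S3]{AGK09}.

\section{Wall crossing, blow-downs and covers}

\subsection{Wall crossing}

\begin{lma}\label{l:unobs}
If $J\in\mA(X,\G,P)$ is integrable, then $H^2(T_X(-\log\G))=0$.
\end{lma}
\begin{proof}
Otherwise Serre duality gives a non-zero map $\mathcal O(-K)\to\Omega^1(\log\G)$. It defines a foliation $\mathcal F$ with conormal class $N^*=-K+Z-\G_0$, where $Z\ge0$ and $\G_0$ is supported on $\G$. Since $P$ is nef and $K_{\mathcal F}=K-N^*$, we get $PK_{\mathcal F}\le2KP<0$. So $K_{\mathcal F}$ is negative on an ample class, and by Miyaoka's theorem \cite{Miy87} the general leaf is a rational curve.

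Take a blow-up $\pi:X'\to X$ on which $\mathcal F$ is a ruling, with general fiber $f$. Near $f$, the pulled back logarithmic form is a multiple of $dt$, where $t$ is a coordinate on the base. Such a form has no logarithmic pole along a horizontal curve. So we get a non-zero map $\pi^*\mathcal O(-K)|_f\to\mathcal O_f$. But $-\pi^*K\cdot f\ge-K_{X'}\cdot f=2$, a contradiction.
\end{proof}

Recall that $\mA_\G$ is a co-oriented submanifold of the space of almost complex structures. Its normal space is the sum of the cokernels of the normal Cauchy--Riemann operators of the curves \cite{AM00}. At an integrable $J$ this is $\bigoplus_{C\in\G}H^1(N_C)$. The sequence
\[
0\to T_X(-\log\G)\to T_X\to\bigoplus N_C\to0
\]
and Lemma \ref{l:unobs} show that $H^2(T_X)=0$, and that $H^1(T_X)$ surjects onto this normal space. So the integrable locus is a manifold, transverse to $\mA_\G$ along $\mA(X,\G,P)$; compare \cite[\S2]{AGK09}.

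\begin{prp}\label{p:wall}
Suppose $(X,\G',P_0)$ is good for all $\G'\supsetneq\G$. Then for all $P\in\G^\perp$ near $P_0$, there is an inclusion $\mA(X,\G,P_0)\subset\mA(X,\G,P)$, and it induces an isomorphism of defects.
\end{prp}
\begin{proof}
By Lemma \ref{l:walls}, $\mA(X,\G,P)$ is the finite disjoint union of the $\mA(X,\G',P_0)$, over those $\G'\supset\G$ with $P>0$ on $\G'\setminus\G$. If the stratum of $\G''$ meets the closure of the stratum of $\G'$, then by Gromov compactness each class of $\G'$ is a sum of classes of $\G''$. This defines a partial order with least element $\G$.

Remove the strata other than $\G$ one at a time, always taking a maximal one. At each step we remove from a manifold $V$ a closed co-oriented submanifold $Z$, of some codimension $c\ge0$, to which $V^{int}$ is transverse. The Thom isomorphism \cite{Ee61}, applied on homotopy quotients, identifies
\[
H_*(V^{int},V^{int}\setminus Z)\to H_*(V,V\setminus Z)\quad\text{with}\quad H_{*-c}(Z^{int})\to H_{*-c}(Z).
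\]
As $Z$ is good, removing it does not change the defect.
\end{proof}

\subsection{Blow-downs}
Fix a labelled combinatorial type $\Theta$ of normal crossing configuration on $X$. Suppose it contains a $(-1)$-curve $E$ which meets the other components in at most two points. Let $(\ov X,\ov\Theta)$ be the blow-down. Let $\Phi\subset\ov X$ be the set of points whose blow-up reproduces the type $\Theta$. It is the complement of $\ov\Theta$, a component minus its nodes, or a finite set of nodes.

Let $V$ be the space of pairs consisting of a tamed $J$ and a $J$-holomorphic configuration of type $\Theta$, and define $\ov V$ likewise. We allow $C^0$-open side conditions on $J$, provided they correspond under complex blow-up at points of $\Phi$.

\begin{lma}\label{l:blow}
The space $V\hq\Dh$ is weakly equivalent to the bundle over $\ov V\hq\Dh$ with fiber $\Phi$, compatibly with integrable parts. Hence, if $\ov V$ is strongly good, so is $V$. If $\ov V$ is good and $\ov\Theta$ is a forest, then $V$ is good.
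\end{lma}
\begin{proof}
The homotopy quotients classify smooth families with a marking of homology. Homologous exceptional spheres are related by $\Dh$, so markings pass to the blow-down. Call a family in $V$ \emph{straight} if $J$ is integrable near $E$, locally uniformly in the parameter. Call a family in $\ov V$ with a section $x\in\Phi$ straight if $J$ is integrable near $x$. Complex blow-up and blow-down are mutually inverse on straight families. They preserve integrability, and also tameness \cite{MP94}. So it suffices to deform any family over a disc, straight near the boundary, to a straight family relative to the boundary.

Choose a holomorphic structure on the normal bundle of $E$, and a tubular neighborhood whose derivative along $E$ is complex linear and whose fibers include the branches of $\Theta$ crossing $E$. These choices form a contractible space. Over the boundary they can be made holomorphic, since a neighborhood of a $(-1)$-curve is standard. We obtain integrable structures $J'$ near $E$ which preserve $\Theta$, agree with $J$ on $TX|_E$, and equal $J$ over the boundary.

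Write $J'=(1+W)J(1+W)^{-1}$ with $W$ anti-linear, and cut $W$ off in a thin neighborhood of $E$. The resulting deformation is $C^0$-small and keeps $\Theta$ holomorphic. The same construction works at a point $x$, using a chart in which the branches are axes.

In the last statement the monodromy acts trivially on $H^*(\ov X)$ and $H^*(\ov\Theta)$ and fixes the nodes. So it acts unipotently on $H_*(\Phi)$, and we can compare Serre spectral sequences.
\end{proof}

\subsection{Covers}
Let $R$ be a negative definite forest of curves. Note that $H_1(X\setminus R)$ is the cokernel of $H_2(X)\to\ZZ^R$. It vanishes exactly when $R$ spans a primitive sublattice.

\begin{lma}\label{l:cover}
\leavevmode
\begin{enumerate}
\item After changing $J$ near $R$, any finite cover of $X\setminus R$ extends to a holomorphic map $\pi:\wt X\to X$ from a closed tamed almost complex manifold. Pull-backs of taming classes are limits of taming classes.
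\item Let $D$ be a connected union of curves disjoint from $R$, supporting an effective nef class $L$ with $L^2>0>KL$. Then $H_1(D)\to H_1(X\setminus R)$ is onto.
\end{enumerate}
\end{lma}
\begin{proof}
(1) Make $J$ integrable near $R$ as in Lemma \ref{l:blow}, first at the nodes and then along the components. The cover extends to a normal branched cover, which we resolve. The pull-back of a taming form is positive on all complex lines outside $\ker d\pi$. Since $\pi$ is projective near $R$, there is a closed form supported near $\pi^{-1}(R)$ and positive on $\ker d\pi$. Add a small multiple of it.

(2) Otherwise there is a connected cyclic cover in which $D$ has at least two disjoint lifts. Then $b^+(\wt X)\ge2$, so $K_{\wt X}$ is effective \cite{Tau96}. But it is negative on a lift of $L$, which is nef.
\end{proof}

\section{Triples of rank one}\label{s:rank1}

\subsection{Basic setup}
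In this section $(X,\G,P)$ is a non-empty triple of rank one with $\rho\ge3$. We assume that each $C_i\in\G$ has $C_i^2=-n_i\le-2$. Let $C_i^*$ be the effective $\QQ$-divisor on $\G$ with $C_i^*C_j=-\delta_{ij}$. Put
\[
\Delta=\sum(n_i-2)C_i^*=\sum e_iC_i,\qquad\text{so that}\quad e_i\ge1-2/n_i .
\]
Rescale so that $P=-K-\Delta$. Then $\nu(P)=P^2$. The \textbf{degree} of a class $A$ is $PA$.

Let $J\in\mA_\G$, and let $A\notin\G$ be a curve. The class $A+\sum(AC_i)C_i^*$ is orthogonal to $\G$ and has positive area, so
\begin{equation}\label{e:proj}
A+\sum(AC_i)C_i^*=\frac{PA}{P^2}\,P,\qquad PA>0 .
\end{equation}
Hence $\mA(X,\G,P)=\mA_\G$, and $KA<0$. By Lemma \ref{l:irr}, the classes of the $(-1)$-curves do not depend on $J$. Such a curve $E$ has
\begin{equation}\label{e:deg}
PE=1-\sum e_i\,EC_i>0 .
\end{equation}

\begin{lma}\label{l:zariski}
Let $\pi:X\to\ov X$ contract one or more disjoint $(-1)$-curves. Suppose $\ov\G=\pi_*\G$ consists of sphere classes of negative square. Then $\mA_{\ov\G}=\mA(\ov X,\G_1,P_1)$ for a positive triple with $\nu(P_1)\ge\nu(P)$. If $\Delta=0$, then $P_1=-K_{\ov X}$.
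\end{lma}
\begin{proof}
By \eqref{e:proj}, $\ov P=\pi_*P$ is an effective combination of $\ov\G$. It is non-negative on $\ov\G$, so it is nef for every $J\in\mA_{\ov\G}$. It is positive on any curve $A\notin\ov\G$. Otherwise $\pi^*A$ would lie in the span of $\G$ and be non-negative on $\G$, so $-A$ would be an effective combination of $\ov\G$.

Let $-K_{\ov X}=\ov P+\pi_*\Delta=P_1+N$ be the Zariski decomposition. Here $P_1$ is the largest nef subdivisor, which depends only on intersection numbers \cite{Bau09}. We have $P_1\ge\ov P$, $N\ge0$ and $P_1N=0$. So $\nu(P_1)=P_1^2\ge P^2$. With $\G_1=\{C\in\ov\G:P_1C=0\}$, we get $\mA_{\ov\G}\subset\mA(\ov X,\G_1,P_1)$.

For $J$ in the latter space, every curve outside $\G_1$ is $K$-negative. So the classes in $\ov\G\setminus\G_1$ are exceptional, and they are curves by Lemma \ref{l:irr}.
\end{proof}

A \textbf{tree curve} is a $(-1)$-curve $E$ such that $E\G\le2$ and $\G\cup E$ is a forest. The goal of this section is the following trichotomy.

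\begin{prp}\label{p:tri}
At least one of the following holds.
\begin{enumerate}
\item[(T)] There is a tree curve.
\item[(N)] There is a $(-1)$-curve $C$ and an anticanonical cycle $D\subset\G\cup C$, which has normal crossings for every $J\in\mA_\G$. Blowing down components of $D$ turns $D$ into an irreducible nodal curve on a surface $Y$. The rest $R$ of $\G$ is a configuration of $(-2)$-curves spanning $K_Y^\perp\otimes\QQ$, of type $3A_2$, $2A_3+A_1$, $2A_4$ or $A_5+A_2+A_1$.
\item[(S)] $\nu(P)\le\frac13$ and $H_1(X\setminus\G)\ne0$. The connected components of $\G$ are resolution graphs of quotient singularities, whose orders $r_x$ satisfy $\sum(1-1/r_x)>3$.
\end{enumerate}
\end{prp}

We use an intermediate alternative, to be resolved in Section \ref{s:anti}.
\begin{enumerate}
\item[(A)] For some $(-1)$-curve $C$, there is a cycle or tripod $D\subset\G\cup C$ in the class $-K$.
\end{enumerate}
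Fix $J$. Until Section \ref{s:anti} we assume that (T) and (A) both fail, and we prove (S).

\subsection{Minimal curves}
Let $p>0$ be the least degree of an exceptional class. Applying (F4) to the taming class $P+\epsilon[\w]$, we see that $p$ is attained by a $(-1)$-curve. Call such curves \textbf{minimal}. Every curve $A\notin\G$ satisfies
\begin{equation}\label{e:min}
PA\ge p .
\end{equation}
Indeed, if $A^2\ge0$, then (F3) applied to $A+\epsilon[\w]$ gives $PA\ge-pKA$.

\begin{lma}\label{l:adjoint}
Let $Z\ne0$ be effective and non-negative on $\G$, with $PZ<2p$.
\begin{enumerate}
\item We have $PZ\ge p$. If $Z^2<0$, then $Z$ is a $(-1)$-curve.
\item If $Z=K+D$ for a cycle or tripod $D\subset\G\cup E$, with $E$ a $(-1)$-curve, then $Z$ is a $(-1)$-curve disjoint from $D$.
\end{enumerate}
\end{lma}
\begin{proof}
Since $\G$ is negative definite, $Z$ is not supported on $\G$. By \eqref{e:min}, $Z=G+Z'$ with $G\notin\G$ a curve and $Z'$ supported on $\G$. Suppose $ZG<0$. Then $G^2=-1$ and $GZ'=0$, so $Z'^2=ZZ'\ge0$ and $Z'=0$. This proves (1).

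For (2), we first show $G\ne E$. Suppose $G=E$. If $D$ is a cycle, then $Z'=K+D-E$ has degree $-P^2\neq0$, which is absurd. If $D$ is a tripod, then $Z'D_j=-1$ for all $j$, so $Z'$ contains all three $D_j$. This contradicts $Z'E=1$.

So $Z$ does not contain $E$, and $Z$ is orthogonal to every component of the connected divisor $D$. Hence $Z$ is disjoint from $D$, and $ZG=KG<0$.
\end{proof}

Let $C$ be minimal. If $\G\cup C$ is not a forest, it contains a connected reduced divisor $D\ni C$ in which each component meets the rest at least twice. Then $K+D$ is effective, non-negative on $\G$, and of degree $p-P^2<p$. So it vanishes, and (A) holds. We conclude:
\begin{equation}\label{e:three}
\text{for every minimal $C$, $\G\cup C$ is a forest and $C\G\ge3$.}
\end{equation}

Let $D_0,D_1,D_2$ be the three curves of $\G$ met by $C$ with the smallest values $n_0\le n_1\le n_2=n$. By \eqref{e:deg}, these values are $(2,2,n)$, or $(2,3,n)$ with $n\le5$. Put $D=2C+D_0+D_1+D_2$. The class $K+D$ is non-negative on $\G$, so Lemma \ref{l:adjoint} gives a $(-1)$-curve $G$ disjoint from $D$ with
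\begin{equation}\label{e:G}
G=K+D,\qquad PG=2p-P^2,\qquad P^2\le p .
\end{equation}

Suppose $n_1=2$. Then $F=2C+D_0+D_1$ is a nef fiber class of degree $2p$, and $G$ lies in a fiber. Since $KF=-2$, the $(-1)$-curves of this fiber have total multiplicity at least two. By \eqref{e:min} the total is exactly two, and these curves are minimal. A horizontal $C_i\ne D_2$ satisfies $GC_i=(K+F+D_2)C_i\ge FC_i$.

If $G$ has multiplicity two, there is no such $C_i$, and $G\G\le2$. Otherwise the fiber contains a second $(-1)$-curve $E$, of multiplicity one. It meets exactly one other fiber component, and no horizontal member of $\G$ except $D_2$. Since $ED_2=1+EG$, we get $E\G=2$. Both cases contradict \eqref{e:three}.

\subsection{Tripods of type $(2,3,n)$}
Now $p\le\frac13$, so $\nu(P)\le\frac13$. By \eqref{e:deg}, $C$ meets no fourth curve of $\G$. For $C_i\not\subset D$,
\begin{equation}\label{e:w}
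GC_i=n_i-2+a_i,
\end{equation}
where $a_i=1$ if $C_i$ meets some $D_j$, and $a_i=0$ otherwise. By \eqref{e:deg}, each such $C_i$ has $n_i\le3$, and at most two have $n_i=3$. Let $\beta$ be the sum of the coefficients $e_i$ of these $(-3)$-curves. From $KG=-1$ we get $K^2=2-n$. So $\G$ has $n+7$ members, and
\begin{equation}\label{e:P2}
P^2=2-n+e(D_1)+(n-2)e(D_2)+\beta .
\end{equation}
As $e(D_1)+e(D_2)<1$, we have $\beta>0$. Let $B\not\subset D$ be a $(-3)$-curve.

Contracting $G,C,D_0,D_1$ gives a surface $Y$ of degree $6-n$, on which $D_2$ is anticanonical. Consider the members of $\G$ which, after contracting $G$, are $(-2)$-curves disjoint from $D$. They lie in $K_Y^\perp=E_{n+3}$. Since $D$ is simply connected, Lemma \ref{l:cover}(2), applied to the pull-back of $-K_Y$, shows that they span a primitive sublattice. Thus:
\begin{equation}\label{e:prim}
\text{if there are $n+3$ such curves, they form the Dynkin diagram $E_{n+3}$.}
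\end{equation}

We write $[n_1,\dots,n_k]$ for a chain of curves with squares $-n_i$, and $2^k$ for $k$ consecutive entries $2$. If $H_1(X\setminus\G)=0$, the discriminant group of $\G$ equals that of the rank one lattice $\G^\perp$, and so is cyclic. Hence $H_1(X\setminus\G)\ne0$ whenever two connected components of $\G$ have determinants with a common factor.

\subsubsection*{Case I: $\G\cup G$ is not a forest}
Let $D'$ be a shortest cycle through $G$. The class $K+D'$ has degree less than $2p$, so it is a $(-1)$-curve $G'$ by Lemma \ref{l:adjoint}.

Suppose $D'$ contains some $D_j$. Since $G$ meets both its neighbors, $D'$ has length four, and $GC_i\le1$ for all $i$. Then $B\not\subset D'$ and $G'B\ge2$. Also $G'D_l\ge1$ for some $l\in\{1,2\}$. This contradicts \eqref{e:deg}.

So $G'C=-1$, that is, $G'=C$. Hence $CC_i=n_i-2+D'C_i$ for all $C_i\not\subset D'$. It follows that $n=3$, that $D'$ meets $D_0$ once and meets no other such $C_i$, and that all these $C_i$ other than $D_1,D_2$ are $(-2)$-curves. By \eqref{e:w}, $\G$ consists of two isolated $(-3)$-curves, a chain $[2^k,3]$ starting with $D_0$, and an ADE configuration $R$.

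The curves counted in \eqref{e:prim} form $A_{k-1}+R$, and there are six of them. So $k=1$ and $R=E_6$. The orders are $3,3,5,24$, and (S) holds.

\subsubsection*{Case II: $\G\cup G$ is a forest}
Then $G$ meets at least three curves of $\G$, lying in distinct connected components. By \eqref{e:w}, each $D_j$ has at most one neighbor $N_j$, which is a $(-2)$-curve. The curves met by $G$ are the $N_j$ and the $(-3)$-curves outside $D$. Each component of $\G$ contains at most one curve with $n_i>2$.

Suppose only one neighbor $N$ exists. Then there are two $(-3)$-curves $B,B'$, and \eqref{e:prim} applies. On $Y$ we have $-KN=a\in\{1,2,3\}$ and $N^2=a-2$. So the projection of $N$ to $E_{n+3}\otimes\QQ$ has norm $a^2/(6-n)-a+2$, which is at most $2,\frac72,8$ for $n=3,4,5$. But this projection is a dominant weight, positive on the two simple roots $B$ and $B'$. By the inverse Cartan matrices its norm is at least $4,\frac{11}2,10$, a contradiction.

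So at least two of the $N_j$ exist. Then $n\ne5$, since otherwise $e(D_1)+e(D_2)\ge1$.

Put $d(C_i)=-(C_i^*)^2$ and $d_j=d(D_j)$. Then $e(B)=d(B)$, $e(D_1)=d_1$ and $e(D_2)=(n-2)d_2$. Squaring \eqref{e:proj} for $A=C$ gives
\begin{equation}\label{e:dioph}
(d_0+d_1+d_2-1)\,P^2=p^2,\qquad p=1-d_1-(n-2)d_2 .
\end{equation}
The numbers $d$ are computed by the rule $1/d(C_i)=n_i-\sum d'$. The sum runs over the neighbors of $C_i$, and $d'$ is the value of $d$ at that neighbor in $\G\setminus C_i$. In an ADE graph, $d=a/(a+1)$ at an end of $A_a$, and otherwise $d=1$ or $d\ge\frac65$. So a $(-3)$-curve has $d=(m+1)/(2m+3)$ at the end of $[3,2^m]$, and $d\ge\frac12$ otherwise.

\emph{The case $n=3$.} Equations \eqref{e:P2} and \eqref{e:dioph} become $1/p=1/d_0+1/\beta$. Here $1/d_0\le2$ and $1/\beta\le3$. If $N_1$ and $N_2$ both exist, then $1/p\ge5$, so equality holds throughout. Otherwise $N_0$ exists, and $1/d_0\le\frac32$. Then $1/p\in\{\frac{15}4,\frac{21}5,\frac92\}$ and $1/\beta\in\{3,\frac52,\frac73,\frac94\}$. The solutions are as follows, up to exchanging $D_1$ and $D_2$.
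\[
\begin{array}{ccc|l}
1/p&1/d_0&1/\beta&\text{components of }D_0,\ D_1,\ D_2,\ B\\ \hline
5&2&3&A_1,\ [3,2],\ [3,2],\ [3]\\
15/4&3/4&3&\text{type $D$ or $E$},\ [3,2],\ [3],\ [3]\\
15/4&5/4&5/2&A_4,\ [3,2],\ [3],\ [3,2]\\
15/4&3/2&9/4&A_2,\ [3,2],\ [3],\ [3,2^3]\\
21/5&6/5&3&A_5,\ [3,2^2],\ [3],\ [3]\\
9/2&3/2&3&A_2,\ [3,2^3],\ [3],\ [3]
\end{array}
\]
The first and last rows list fewer than ten curves, so there $\G$ has a further ADE component. The order of $[3,2^m]$ is $2m+3$, and a singularity of type $D$ or $E$ has order at least $8$. In every row $\sum(1-1/r_x)>3$, and two determinants have a common factor. So (S) holds.

\emph{The case $n=4$.} Suppose $N_0$ and $N_1$ both exist. Then $2G+N_0+N_1$ is a nef fiber class of degree less than $4p$. The curve $D_2$ is vertical, while $N_2$, if present, is horizontal. So the neighbors of $D_2$ in its fiber lie outside $\G$, and their multiplicities add up to at least $4$. This contradicts \eqref{e:min}. Hence $N_2$ exists, together with exactly one of $N_0,N_1$. As $p>0$, the component of $D_2$ is a chain $[4,2^k]$, and $d_2=(k+1)/(3k+4)$.

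(a) Suppose $N_1$ exists. Then $p>0$ forces the components $[3,2]$ and $[4,2]$, and $p=\frac1{35}$. Since $d_0=\frac12$, equations \eqref{e:dioph} and \eqref{e:P2} give $P^2=\frac2{455}$ and $\beta=\frac6{13}$. So $B$ is the end of $[3,2^5]$. Let $M$ be its neighbor, and put $Z=10P-D_2^*-M^*$.

(b) Suppose $N_0$ exists. Then $d_1=\frac13$, and the equations become
\[
P^2=\beta-\tfrac13-2p,\qquad 6+\frac{9k}2=\frac1p=\frac2{\beta-\frac13}+\frac1{2(d_0-\frac13)} .
\]
Thus $\frac13<\beta\le\frac13+3p<\frac23$. So $B$ is unique, it has a neighbor, and all components are quotient singularities. The components of $D_0,D_1,D_2,B$ have orders at least $3,3,7,5$. If equality holds, they contain only seven curves and there is a fifth component. In all cases $\sum(1-1/r_x)>3$.

So (S) holds unless the determinants are pairwise coprime. In that case the component of $D_0$ has at least three curves, and the last term of the equation lies in $(0,\frac65]$. If $B$ were the end of $[3,2^m]$, counting curves would give $k+m\le5$. The last term would equal $\frac{9k}2-6-\frac{18}m$, which is then negative. So $\beta\ge\frac12$, which forces $k=1$ and $\frac{12}{11}<3-1/\beta\le\frac{20}{17}$. The only admissible sum of values $d'$ in this range is $\frac12+\frac23$. So the component of $B$ is $[2,3,2,2]$, with $p=\frac2{21}$ and $P^2=\frac5{231}$. Let $M$ be the third curve of this chain, and put $Z=3P-D_2^*-M^*$.

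In both (a) and (b), the class $Z$ is integral. Indeed, substitute $P=-K-D_1^*-2D_2^*-B^*$. In (a), the divisors $5D_1^*$ and $7D_2^*$ are integral, and $10B^*+M^*$ has coefficients $(5,5,4,3,2,1)$. In (b), $3D_1^*$ and $7D_2^*$ are integral, and $3B^*+M^*$ has coefficients $(1,2,2,1)$.

One computes $Z^2=KZ=-1$ in both cases, and the degree of $Z$ is $\frac{20}{455}$ or $\frac{15}{231}$. This lies in $(0,2p)$. By (F2) and Lemma \ref{l:adjoint}(1), $Z$ is a $(-1)$-curve. It meets only $D_2$ and $M$, so it is a tree curve, contrary to assumption.

\subsection{Anticanonical triples}\label{s:anti}
To finish Proposition \ref{p:tri}, we assume that (A) holds and (T) fails, and we prove (N). Since $D=-K$, the rest $R$ of $\G$ consists of $(-2)$-curves disjoint from $D$. The components of $D$ span the indefinite space $R^\perp$.

A tripod of type $(2,2,n)$ supports a fiber class, and one of type $(2,3,n)$ contracts to an irreducible curve. If $D$ is a cycle, contract $C$, and keep contracting $(-1)$-curves in the cycle. A cycle of curves with squares at most $-2$ is negative semi-definite. So we reach either an irreducible curve, or a cycle of length at least three in which two adjacent $(-1)$-curves form a fiber and all other components have square at most $-2$.

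Suppose first that $D$ supports a fiber class $F$. Then $R$ is vertical, and the horizontal part of $D$ consists of two sections or of one bisection. A $(-1)$-curve $E$ in another fiber has $ED=1$. As it is not a tree curve, it meets two curves of $R$. So its fiber is $[2,1,2]$, and the horizontal part of $D$ is a bisection ramified in that fiber.

If there are two sections, the fiber in $D$ has at most $\rho-2$ components, so another reducible fiber exists by (F5). This is a contradiction. If there is a bisection $L$, then on the contracted surface $-K=F+L$, and $K^2=4+L^2\le2$. If $j$ is the number of fibers $[2,1,2]$, then $K^2=8-2j$ for a tripod and $K^2=7-2j$ for a cycle. So $j\ge3$, which contradicts the Riemann--Hurwitz formula for the sphere $L$.

Hence $D$ contracts to an irreducible anticanonical curve with one double point, on a surface $Y$ with $K_Y^2>0$. The curves $R$ form a root system of full rank in $K_Y^\perp$. Let $E_1,E_2,\dots$ be the classes of the successive blow-ups leading from $Y$ to $X$; the first is at the double point. By Lemma \ref{l:irr}, each of the following would give a tree curve:
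\begin{itemize}
\item the class $H-E_1-E_2$, if $Y=\CP^2$;
\item the class $F-E_1$, if $F$ is a fiber class on $Y$, non-negative on $R$, with $FR=1$;
\item an exceptional class $e$ on $Y$, non-negative on $R$, with $eR=1$.
\end{itemize}

The full rank root subsystems and their exceptional classes are classical lattice data; see \cite{MZ88} for the diagrams. A class $F$ as above exists for $A_1$, $A_2+A_1$ and $A_3+2A_1$. A class $e$ exists for
\[
A_4,\ D_5,\ E_6,\ A_5+A_1,\ E_7,\ A_7,\ D_6+A_1,\ A_5+A_2,\ A_8,\ A_7+A_1 .
\]
It also exists for each system of rank $8$ with a factor of type $D$ or $E$: take $-K_Y$ minus the highest root of that factor.

For $D_4+3A_1$, $7A_1$, $4A_2$, $2A_3+2A_1$ and $8A_1$, the group $H_1(X\setminus R)$ is not cyclic. These are excluded by Lemma \ref{l:cover}(2), with $L$ the pull-back of $-K_Y$.

The remaining systems are the four in (N), for which $H_1(X\setminus R)$ has order $3,4,5,6$. By the same lemma, $D$ is not simply connected, for any $J\in\mA_\G$. So it is a normal crossing cycle. This proves Proposition \ref{p:tri}. \qed

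\section{Nodal anticanonical curves}\label{s:nodal}

We show that triples of type (N) are strongly good. Finite covering spaces appear here, so homology equivalences would not be enough.

\begin{lma}\label{l:wdp}
A positive triple $(Y,R,-K)$ with $K^2\ge3$ is strongly good.
\end{lma}
\begin{proof}
We use induction on $\rho$, starting from (F7). Curves outside $R$ are $K$-negative, so the classes of the negative curves do not depend on $J$. A cycle or tripod $D$ has $-KD\ge K^2$, because $K+D$ is effective. So a $(-1)$-curve $E$ meets at most two curves of $R$, once each, and these are disjoint.

Contract $E$, to get a triple $(\ov Y,\ov R,-K)$ with $K^2\ge4$. Let $\ov\Theta$ be the union of its negative curves. It contains no cycle of length at most three, so it has normal crossings. Let $\Theta$ consist of $E$ and the proper transform of $\ov\Theta$.

To apply Lemma \ref{l:blow}, we check that blowing up $x\in\Phi$ creates no curve $C'\notin R$ with $KC'\ge0$. Such a curve would come from a curve $C$ with $C^2\ge0$ and with multiplicity $m\ge\delta=-KC$ at $x$. Adjunction and the Hodge index theorem give
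\[
m(m-1)\le C^2-\delta+2\le\delta^2/4-\delta+2 .
\]
So $\delta=1$ and $C^2=0$, which is impossible by parity.
\end{proof}

\begin{lma}\label{l:deg1}
A triple $(Y,R,-K)$ with $K^2=1$ and $R$ of type $A_8$, $A_7+A_1$, $A_5+A_2+A_1$ or $2A_4$ is strongly good.
\end{lma}
\begin{proof}
The exceptional classes are $-K-v$, with $v$ a root of $E_8$. In terms of the fundamental weights of $R$, suitably numbered, take the following pairs of roots:
\[
\varpi_3,\ \varpi_6;\qquad(\varpi_4,0),\ (\varpi_2,\varpi_1);\qquad(\varpi_3,0,\varpi_1),\ (\varpi_2,\varpi_1,0);\qquad(\varpi_1,\varpi_2),\ (\varpi_2,\varpi_4).
\]
Each pair has inner product $1$, and so gives two disjoint $(-1)$-curves. Each of these meets $R$ in at most two points, and no curve of $R$ meets both. After contracting them, the image $\ov R$ consists of negative spheres and its graph has no triangle. By Lemmas \ref{l:zariski} and \ref{l:wdp}, $\mA_{\ov R}$ is strongly good. Now apply Lemma \ref{l:blow} twice.
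\end{proof}

\begin{prp}\label{p:nodal}
A triple of type (N) is strongly good.
\end{prp}
\begin{proof}
Let $\mN(Y,R)$ be the space of pairs $(J,D)$, where $J\in\mA_R$ and $D$ is a curve of geometric genus zero in the class $-K_Y$. As $H_1(Y\setminus R)\ne0$, Lemma \ref{l:cover}(2) shows that $D$ is nodal. By Lemma \ref{l:blow}, it suffices to show that $\mN(Y,R)$ is strongly good.

We may assume $K_Y^2=1$. For $3A_2$, blow up the points where $D$ meets two of the three $(-1)$-curves. For $2A_3+A_1$, blow up the point where $D$ meets a $(-1)$-curve joining ends of the two chains $A_3$. The results have types $A_8$ and $A_7+A_1$, and by Lemma \ref{l:blow} the spaces $\mN$ have equivalent homotopy quotients.

By Lemma \ref{l:deg1}, it remains to prove that $\mN(Y,R)\to\mA_R$ is a finite covering. The curve $D$ is an immersed sphere whose normal bundle has degree $-1$. So its normal operator is invertible, and the map is a local homeomorphism.

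To see that it is proper, let $J_k\to J$ in $\mA_R$, and suppose that $D_k$ converges to a reducible stable map of genus zero. Its image is $A+\theta$, where $A$ is a curve with $-KA=1$ and $\theta\ne0$ is supported on $R$. From $A^2=1+\theta^2\ge-1$ we see that $A$ is a $(-1)$-curve and $\theta$ is a root. Since $A$ is non-negative on $R$, $\theta$ is the sum of all curves in one chain $A_m\subset R$. So the image is a cycle.

This cycle has normal crossings. That is automatic for $m\ge3$. For $m\le2$, the other components of $R$ form $A_7\subset A_1^\perp$, $A_5+A_2\subset A_1^\perp$ or $A_5+A_1\subset A_2^\perp$. None of these is primitive, so by Lemma \ref{l:cover}(2) the cycle is not simply connected.

The domain of the stable map is a tree. So at some node of the cycle the two branches are not joined in the domain. One branch lies on a curve $R_1\in R$. Near the other branch the convergence is smooth, so $D_k$ meets the $J_k$-curve in the class $R_1$. This contradicts $KR_1=0$.
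\end{proof}

\section{Conclusion of the Main Theorems}

\subsection{Proof of Theorem \ref{t:main2}}
We prove that all triples with $\nu(P)>2^{-j}$ are good. The induction is first on $j\ge0$, then on $\rho$, then on the rank. By (F7) we may assume $\rho\ge3$, and that the triple is non-empty.

\subsubsection*{Step 1: $\G$ contains a $(-1)$-curve}
Contract it. By Lemma \ref{l:forest} we get a positive triple with the same class $P$, and the side conditions correspond. So Lemma \ref{l:blow} and induction on $\rho$ apply. From now on all $n_i\ge2$, and we define $\Delta\ge0$ as in Section \ref{s:rank1}.

\subsubsection*{Step 2: rank one}
Apply Proposition \ref{p:tri}. In case (T), contract the tree curve. The space $\mA_{\ov\G}$ is good by Lemma \ref{l:zariski} and induction on $\rho$, so $\mA_\G$ is good by Lemma \ref{l:blow}. Case (N) is Proposition \ref{p:nodal}.

We show that (S) cannot occur. It requires $j\ge1$. Take a connected cyclic cover of $X\setminus\G$ of degree $\ell\ge2$, and extend it to $\pi:\wt X\to X$ by Lemma \ref{l:cover}. Put $\wt\G=\pi^{-1}(\G)$ and $\wt P=\pi^*P$. Then $\wt\G$ resolves quotient singularities, and $\wt P$ is the projection of $-K_{\wt X}$ to $\wt\G^\perp$. This class is a limit of taming classes and is $K$-negative. So $\wt X$ is rational or ruled \cite{Liu96,OO96}.

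It is not ruled over a base of genus $g\ge1$. If it were, contract the $(-1)$-curves in $\wt\G$, so that $\wt P=-K-\wt\Delta$ with $\wt\Delta$ an effective combination of spheres. On a minimal model $\wt P$ would push forward to $-K-\delta F$ with $\delta\ge0$. This has square $8(1-g)-4\delta\le0$, whereas push-forward does not decrease squares.

So $(\wt X,\wt\G,\wt P)$ is a non-empty positive triple with $\nu(\wt P)=\ell\,\nu(P)>2^{-j+1}$. It is good by induction on $j$, and hence contains an integrable structure. Contracting $\wt\G$ then gives a projective surface with quotient singularities and ample anticanonical class. Its orbifold Euler number is
\[
\ell\Big(3-\sum(1-1/r_x)\Big)<0 .
\]
But this number is non-negative whenever $-K$ is nef, by Keel--McKernan \cite[Corollary 1.8.1]{KM99}.

\subsubsection*{Step 3: rank at least two}
By Proposition \ref{p:wall} and induction on the rank, the defect of $(X,\G,P)$ is locally constant in $P$ on the region $\nu>2^{-j}$. Suppose it is non-zero. Put $K'=K+\Delta\in\G^\perp$, and perturb $P$ so that it is not proportional to $K'$. Let $P_t=P+tK'$.

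The number $\delta=(KP_t)^2-K'^2P_t^2$ is independent of $t$, and it is positive by the Hodge index theorem. So $P_t^2$ decreases to a first zero $t_0>0$, with $KP_t<0$ on $[0,t_0]$. Moreover $\nu(P_t)=K'^2+\delta/P_t^2$ increases. Hence $(X,\G,P_t)$ has non-zero defect, and in particular is non-empty, for all $t<t_0$. So each $P_t$ is non-negative on all exceptional classes.

We claim that $F=P_{t_0}$ is proportional to a fiber class. Fix a K\"ahler class $a$, and use (F3) to write $F+\epsilon a=\sum x_ie_i$ with $e_i$ exceptional. As $\epsilon\to0$, we have $\sum x_i\to-KF>0$, the sum $\sum x_i\,ae_i$ stays bounded, and $\sum x_i\,Fe_i\to0$. So a definite part of the weight is carried by the finitely many exceptional classes of bounded area. One of them must be orthogonal to $F$. Blow it down and repeat until $\rho=2$, where the claim is clear.

If the rank is at least three, we can perturb $P$ off the countably many planes spanned by $K'$ and a fiber class. This is a contradiction. So the rank is two, $\G\neq\emptyset$, and we rescale $F$ to be a fiber class.

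The spaces $\mA(X,\G,P_t)$ increase with $t$. Indeed, a curve whose $P_t$-degree decreases to zero at some $t<t_0$ is $K$-negative. It would be a $(-1)$-curve on which later classes $P_t$ are negative. By Proposition \ref{p:wall}, the union $U$ of these spaces has non-zero defect.

For $J\in U$ the class $F$ is nef, and $\G$ is vertical. A vertical curve outside $\G$ projects to a positive multiple of $F$ in $\G^\perp$, so it is $K$-negative. As in Lemma \ref{l:irr}, the components of the reducible fibers therefore form a configuration $\Theta$ independent of $J$. It consists of $\G$ and the exceptional classes in $F^\perp$ that are non-negative on $\G$.

Conversely, let $J\in\mA_\Theta$. Then $F$ is nef, and $P$ is positive on the vertical curves outside $\G$. We may take $P$ rational, so by (F2) it is negative on only finitely many curves. Hence $J\in\mA(X,\G,P+sF)$ for large $s$, and $U=\mA_\Theta$.

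Now contract $(-1)$-curves of $\Theta$ one at a time, using Lemma \ref{l:blow} with the side condition that $F$ is nef. When a fiber has only two components, omit one of them from $\Theta$ before contracting the other. We end with the space of all $J$ on a minimal ruled surface for which $F$ is nef. This is an increasing union of spaces that are good by (F7). So $U$ is good, a contradiction. \qed

\subsection{Proof of Theorem \ref{t:main} and Corollary \ref{c:main}}
The homological statement is the case $\G=\emptyset$. By Lemma \ref{l:walls} we may replace $[\w]$ by a nearby rational class without changing $\mA(X,\emptyset,[\w])$. Polarized surfaces with given numerical invariants form a bounded family. So $\fM_\w$ is the homotopy quotient of a quasi-projective variety, a marked Hilbert scheme, by a linear algebraic group. Its homology groups are therefore finitely generated. The stack is smooth by Lemma \ref{l:unobs}, and connected by the homological statement.

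Let $\w$ be of type $\mathbb A$. Then $Symp_h(X,\w)$ is connected \cite[Theorem 1.5]{LLW22}. By Whitehead's theorem, it remains to show that $\fM_\w$ is simply connected.

For $\rho\le2$ use (F7). Otherwise take $\w$ reduced on $\CP^2\#n\ov{\CP^2}$, so that it is non-negative on the simple roots
\[
l_1=H-E_1-E_2-E_3,\qquad l_i=E_{i-1}-E_i\quad(2\le i\le n).
\]
If $n\le4$, put $L=-K$. If $n\ge5$, the roots $l_1,l_3,l_4,l_5$ form a diagram $D_4$, so $\w$ is positive on one of them. Let $L$ be, respectively,
\[
H,\qquad 2H-E_1-E_2,\qquad 3H-E_1-E_2-E_3,\qquad 3H-E_1-\dots-E_4 .
\]
In each case $L$ is non-negative on the simple roots, and vanishes on every root of zero $\w$-area. It is the pull-back of an ample class on a rigid del Pezzo surface $Y$ of degree at least five. The homologically trivial automorphisms of $Y$ form a connected group $\mathrm{Aut}_h(Y)$.

Consider the blow-ups of $Y$ at $m=\rho-b_2(Y)$ distinct ordered points. This is a complete family over the simply connected manifold $\mathrm{Conf}_m(Y)$. Let $U$ be the open set where $[\w]$ is ample.

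At a point outside $U$, the class $[\w]+tL$ is ample for large $t$. So for some $t\ge0$ it is nef and vanishes on a curve $C$, which is an embedded sphere by Lemma \ref{l:forest}. This is not a $(-1)$-curve, because $[\w]$ is symplectic and $L$ is nef. In particular $LC>0$. Nor is it a $(-2)$-curve. Such a curve would be a positive root, forcing $t=0$ and $\w(C)=0$, and hence $LC=0$.

So $C^2\le-3$. By Lemma \ref{l:unobs}, the complement of $U$ lies in countably many submanifolds of complex codimension at least two. Hence $U$ and $U\hq\mathrm{Aut}_h(Y)$ are simply connected. The latter is a non-empty Zariski open substack of the smooth connected stack $\fM_\w$, so its fundamental group surjects onto $\pi_1(\fM_\w)$. This proves Theorem \ref{t:main}.

A simply connected space with finitely generated homology groups has finitely generated homotopy groups. For $n$ equal balls of capacity $c<\min(\frac13,\frac3n)$, the form is positive and of type $\mathbb A$. All the $E_i$ have minimal area, so by (F4) every surface in $\fM_\w$ is a blow-up of $\CP^2$ at distinct points. The condition in Corollary \ref{c:main} is the Nakai--Moishezon criterion for these blow-ups. \qed

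\appendix
\section{The tamed Nakai--Moishezon criterion}\label{s:NM}

We prove Proposition \ref{p:NM}. The averaging of curves below goes back to Taubes \cite{Tau11}, and decompositions of currents along almost complex curves were studied by Elkhadhra \cite{Elk10}. A \emph{positive current} is a current given by a finite positive measure on the bundle of complex lines in $TX$.

\begin{lma}\label{l:siu}
Let $T$ be a closed positive current and $C$ a curve. Then $T=\lambda[C]+T'$, where $\lambda\ge0$ and $T'$ is closed and positive with no mass on $C$. Any such $T'$ satisfies $T'\cdot C\ge0$.
\end{lma}
\begin{proof}
Let $u:\Sigma\to X$ parametrize $C$. Extend it to a family $u_v$, for $v$ near $0\in\mathbb R^N$, such that each map $v\mapsto u_v(z)$ is a submersion and each $u_v$ is $J$-holomorphic on fixed small discs around the critical points of $u$. This is possible because, on a small disc, the linearized equation is surjective and has solutions with any value at the center.

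Average the currents $(u_v)_*[\Sigma]$ against a bump function of radius $\epsilon$ in $v$. We get a smooth closed form $\tau_\epsilon$, dual to $C$ and supported within distance $O(\epsilon)$ of $C$.

Inside the discs the contribution to $\tau_\epsilon$ is non-negative on complex lines. Outside them, the averaged area measure has density $O(\epsilon^{-2})$, and the tangent planes are within angle $O(\epsilon)$ of being complex. The wedge product of such a plane with a complex line is at least $-O(\epsilon^2)$. So $\tau_\epsilon(\xi)\ge-c$ for every unit complex line $\xi$, with $c$ independent of $\epsilon$. Letting $\epsilon\to0$ proves the last assertion.

Near a compact embedded piece of $C$, the same computation gives $\tau_\epsilon(\xi)\ge c'\epsilon^{-2}\vartheta^2-c$ on a tube $N_\epsilon$ of radius comparable to $\epsilon$. Here $c'>0$, and $\vartheta$ is the angle between $\xi$ and $C$. Since $T(\tau_\epsilon)=T\cdot C$ is constant,
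\[
\int_{N_\epsilon}\vartheta^2\,dT=O(\epsilon^2).
\]
So $1_CT$ is tangent to $C$. Let $\chi_\epsilon$ be a cut-off function of the distance to $C$, supported in $N_\epsilon$ and equal to $1$ near $C$. For a $1$-form $\phi$ supported near this piece,
\[
|T(d\chi_\epsilon\wedge\phi)|\le\mathrm{const}\int_{N_\epsilon\setminus C}(1+\vartheta/\epsilon)\,dT .
\]
This tends to $0$ by the Cauchy--Schwarz inequality. Thus $1_CT$ is closed along the connected regular part of $C$, and so is a constant multiple of $[C]$ there. A closed $2$-current of finite mass has no atoms, so the singular points contribute nothing.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:NM}]
The classes in $\mP$ that are positive on all curves form an open set $\mathcal K$, by Lemma \ref{l:walls}. Let $b\in\mathcal K$ be rational. By (F2), a multiple of $b$ is a sum of curves $C_i$. Given a closed positive current $T$, write $T=\sum\lambda_i[C_i]+T'$ with $T'$ having no mass on any $C_i$. Then $b\cdot T'\ge0$ by Lemma \ref{l:siu}, and so $b\cdot T\ge0$.

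Hence $\mathcal K$ lies in the interior of the cone dual to the classes of closed positive currents. Since $J$ is tamed, Sullivan's duality theorem \cite[Theorem I.7]{Sul76} says that this interior consists of taming classes.
\end{proof}

\end{document}
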